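\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cG}{\check G}
\newcommand{\cM}{\check M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mC}{\mathcal C}
\newcommand{\mF}{\mathcal F}
\newcommand{\mS}{\mathcal S}
\newcommand{\mN}{\mathcal N}
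\newcommand{\mP}{\mathcal P}
\newcommand{\rR}{\mathrm R}
\newcommand{\rW}{\mathrm W}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\rk}{\on{rk}}
\newcommand{\rad}{\on{rad}}
\newcommand{\is}{\simeq}

\begin{document}

\title{Derived Satake equivalence for real groups with connected minimal parabolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a derived geometric Satake equivalence for every real reductive group whose minimal parabolic subgroup is connected. The spectral side is the category of equivariant perfect modules over an explicit polynomial algebra. For every other real group, we show that no equivalence of this shape extends the abelian real Satake equivalence. The theorem covers the quaternionic groups $\Sp(p,q)$ and $\SO^*(2n)$ and exceptional groups of types $E_6$, $E_7$ and $F_4$. It gives the local equivalence of categories conjectured by Ben-Zvi, Sakellaridis and Venkatesh for every symmetric variety $G/G^\theta$ with hyperspherical cotangent bundle. The proof is uniform, and rests on the Poisson bracket that loop rotation puts on the Ext algebra.
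\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Real and relative Satake categories}
Fix a connected complex reductive group $G$, with dual group $\cG$, and a real form $G_\bR$. Let $K=G^\theta$ be the corresponding symmetric subgroup and put $X=G/K$. Two Satake categories are attached to these data. The real one,
\[\mC=D^b(\fL^+G_\bR\backslash\Gr_\bR),\]
consists of spherical constructible complexes on the real affine Grassmannian. The relative one, $D^b(\fL X/\fL^+G)$, consists of such complexes on the loop space of $X$. Chen and Nadler \cite{CN} proved that they are equivalent when $G_\bR$ is connected.

Nadler \cite{Na} constructed a reductive subgroup $\cG_X\subset\cG$ and an embedding $W\mapsto\IC_W$ of $\Rep(\cG_X)$ into the perverse sheaves in $\mC$. A derived Satake equivalence extends this embedding to a description of all of $\mC$ by $\cG_X$-equivariant modules. In this paper we determine the real groups that have such an equivalence, and we compute it for all of them.

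\subsection{Reminder on the known cases}
For complex groups the equivalence is due to Bezrukavnikov and Finkelberg \cite{BF}. Chen, Macerato, Nadler and O'Brien \cite{CMNO} proved
\begin{equation}\label{quaternionic}
D^b(\fL^+\GL_n(\bH)\backslash\Gr_{\GL_n(\bH)})\is D^{\GL_n}_\perf(\Sym(\mathfrak{gl}_n[-4])).
\end{equation}
Chen and O'Brien \cite{CO} treated the types $\mathfrak{so}(2n-1,1)$ and $\mathfrak e_{6(-26)}$. Devalapurkar \cite{D} studied spherical varieties of rank one by homotopy-theoretic methods. Most recently, Chen, Devalapurkar, Macerato and Nadler \cite{CDMN} treated $\mathrm U(p,q)$. They write that they expect to handle the other Hermitian cases without roots of type $N$ in future work. Related results for twisted loop spaces of symmetric varieties appear in \cite{Ch1,Ch2}.

For an arbitrary connected real group, the de-equivariantized Ext algebra is formal and commutative, by Chen--Yi \cite{CY} and Chen--Nadler \cite{CN}. Ginzburg \cite{G2} describes its spectrum as an affine closure and proves that it is normal. The problem left open by these results is to identify this variety.

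\subsection{Derived Satake for real groups}\label{intro real}
Let $P_\bR\subset G_\bR$ be a minimal parabolic subgroup and $L$ its complexified Levi factor. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\cg$ which is centralized by $\cG_X$ and conjugate to the principal triple of the dual Levi $\check L$. The centralizer $\cg_e$ contains $\cg_X$ and is graded by the eigenvalues $j\geq0$ of $h$.

Say that a simple factor of $\fg_\bR$ has \emph{type $C$} if its restricted root system is $C_r$, $r\geq1$, and its long restricted roots have odd multiplicity $m'$. When $P_\bR$ is connected, each such factor gives a factor $\mathfrak{sp}_{2r}$ of $\cg_X$, with standard representation $\std$. Let $S_X$ be the sum, over the factors of type $C$, of $\std^{\oplus2}$ if $m'=1$ and of $\std$ if $m'>1$. Put
\[V_X=S_X[-1]\oplus\bigoplus_{j\geq0}(\cg_e/\cg_X)_j[-j-2].\]
Throughout, $\Sym$ denotes the ordinary polynomial algebra, even on generators of odd degree. We regard it as a dg-algebra with zero differential.

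\begin{thm}[see Theorem \ref{main}]\label{main intro}
If $P_\bR$ is connected, there is an equivalence of dg-categories
\[D^b(\fL^+G_\bR\backslash\Gr_\bR)\is D^{\cG_X}_\perf(\Sym(V_X))\]
which sends $\IC_W$ to $\Sym(V_X)\otimes W$ for every $W\in\Rep(\cG_X)$.

If $P_\bR$ is disconnected, there is no equivalence with this property, whatever dg-algebra is put in place of $\Sym(V_X)$.
\end{thm}

For $\GL_n(\bH)$ we have $S_X=0$ and $\cg_e/\cg_X=\mathfrak{gl}_n$ in weight $2$, which recovers \eqref{quaternionic}. Table \ref{answers} lists $V_X$ for the simple types not covered by \cite{BF,CMNO,CO,CDMN}. Each of them occurs for some group with $P_\bR$ connected (Remark \ref{existence}). The first three rows complete the picture for the classical groups over $\bH$.

\begin{table}[ht]
\small
\[\begin{array}{l|c|l}
\fg_\bR&\cg_X&V_X\\ \hline
\mathfrak{sp}(p,p+k)&\mathfrak{sp}_{2p}&\wedge^2[-4]\oplus\std[-2k-1]\oplus\std[-2k-3]\oplus\bigoplus_{i=1}^k\bC[-4i]\\
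\mathfrak{so}^*(4p)&\mathfrak{sp}_{2p}&\wedge^2[-4]\oplus\std[-1]^{\oplus2}\\
\mathfrak{so}^*(4p+2)&\mathfrak{sp}_{2p}&\wedge^2[-4]\oplus\std[-3]^{\oplus2}\oplus\bC[-2]\\
\mathfrak{so}(2n,1)&\mathfrak{sp}_2&\std[-1]\oplus\std[1-2n]\oplus\bigoplus_{i=1}^{n-1}\bC[-4i]\\
\mathfrak{so}(2n,2)&\mathfrak{sp}_4&\wedge^2_0[2-2n]\oplus\std[-1]^{\oplus2}\oplus\bigoplus_{i=1}^{n-2}\bC[-4i]\\
\mathfrak e_{6(-14)}&\mathfrak{sp}_4&\wedge^2_0[-6]\oplus\std[-5]^{\oplus2}\oplus\bC[-2]\oplus\bC[-4]\oplus\bC[-8]\\
\mathfrak e_{7(-25)}&\mathfrak{sp}_6&\wedge^2_0[-8]\oplus\std[-1]^{\oplus2}\oplus\bC[-4]\oplus\bC[-12]\\
\mathfrak f_{4(-20)}&\mathfrak{sp}_2&\std[-5]\oplus\std[-11]\oplus\bC[-4]\oplus\bC[-8]\oplus\bC[-12]
\end{array}\]
\caption{Here $\wedge^2=\wedge^2\std=\wedge^2_0\oplus\bC$ and $n\geq2$. Each compact central circle of $G_\bR$ adds a summand $\bC[-2]$.}\label{answers}
\end{table}

\subsection{Relative Langlands duality}
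The generic stabilizer of $G$ on $T^*X$ is the complexification of a maximal compact subgroup of $P_\bR$. So $P_\bR$ is connected exactly when $T^*X$ satisfies the connectedness condition in the definition of a hyperspherical variety \cite[\S3.5]{BZSV}. The next theorem is the local equivalence of categories conjectured in \cite{BZSV}, for all such symmetric varieties.

\begin{thm}[see Theorem \ref{relative}]\label{relative intro}
Suppose $P_\bR$ is connected. Let $\cM$ be the Whittaker induction of the symplectic representation $S_X$ along $\cG_X\times\mathrm{SL}_2\to\cG$. There is a $\Rep(\cG)$-linear equivalence
\[D^b(\fL X/\fL^+G)\is D^{\cG}_\perf(\mO(\cM))\]
sending the basic sheaf $\delta_X$ to $\mO(\cM)$. Loop rotation induces the Poisson bracket of $\cM$. On Ext groups between Satake sheaves, the Hecke functor $\mF\mapsto\delta_X\star\mF$ is pullback along the moment map.
\end{thm}

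Part of the description holds with no condition on $P_\bR$. For every connected $G_\bR$, the subcategory generated by $\Rep(\cG_X)$ is $D^{\cG_X}_\perf(B)$, where $B$ is the tensor product of $\Sym(\cg_e/\cg_X)$ with a graded domain of explicit dimension (Theorem \ref{general}).

\begin{remark}
The equivalence \eqref{quaternionic} is shown in \cite{CMNO} to be monoidal, and the one in \cite{CDMN} to be linear over the whole derived Satake category of $G$. We do not prove these two refinements in our generality. The compatibilities that we prove are those stated above.
\end{remark}

\subsection{Outline of the proof}
Let $A$ be the de-equivariantized Ext algebra and $\cM=\Spec A$. Since formality is known, it is enough to compute $A$. The proofs in \cite{BF,CMNO,CO,CDMN} do this by comparison with regular centralizers. We show instead that the Poisson bracket of $A$ forces the answer.

Perverse cohomology gives a point $o\in\cM$ with closed orbit $\cG/\cG_X$, and a conical slice $Z=\Spec B$ to this orbit. Equivariant localization computes $\dim Z$ and shows that $\cM$ is generically symplectic. Any space of functions on $Z$ which meets the radical of the bracket at $o$ trivially splits off a polynomial factor of $B$. The moment map provides such a space, namely $\cg_e/\cg_X$. When there is no factor of type $C$, this already accounts for the whole dimension of $Z$.

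Each factor of type $C$ provides functions of degree one, which we find in the intersection cohomology of a single real Schubert variety. If their bracket were degenerate, there would be too many independent commuting functions on a symplectic variety. So they split off as well, and nothing remains.

The description of $A$ on the affine Grassmannian of $K$, and its quantization by loop rotation, come from \cite{BFN} and \cite[\S8]{BZSV}; see also \cite{M,G2}. Section \ref{spectral} is modelled on the structure theorem \cite[Theorem 3.6.1]{BZSV}. That theorem assumes that the variety is smooth, which is the main thing to be proved here.

\subsection{Organization}
Section \ref{groups} classifies the groups with $P_\bR$ connected and states the results that we quote. Section \ref{spectral} contains the Poisson geometry. Section \ref{constructible} verifies its hypotheses for the Ext algebra. Section \ref{results} deduces the main theorems.

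\section{Real groups and their dual groups}\label{groups}

\subsection{Notation}
Choose a maximal split torus $S$ and a maximal torus $T$, both defined over $\bR$, with $S\subset T\subset L$. Choose a Borel subgroup between $T$ and the complexification of $P_\bR$. The conjugation $\eta$ acts on the coweight lattice $\Lambda_T$, with fixed lattice $\Lambda_S$. Put $\sigma=1+\eta:\Lambda_T\to\Lambda_S$. We write $\Lambda_S^+$ for the dominant real coweights and $\rW_X$ for the little Weyl group. The sums of the positive roots of $G$ and $L$ are $2\rho$ and $2\rho_L$.

From now on $H=\cG_X$ and $\fh=\cg_X$. For a dg-algebra $B$ with an action of $H$, the category $D^H_\perf(B)$ is the thick subcategory of equivariant dg-modules generated by the $B\otimes W$, $W\in\Rep(H)$.

\subsection{The real Satake equivalence}
Let $\mS_V$ be the Satake sheaf on $\Gr=\Gr_G$ attached to $V\in\Rep(\cG)$. Let $\rR$ be the real nearby cycles functor and $\delta$ the unit of $\mC$. Let $Q$ be the category of subquotients of the perverse sheaves ${}^pH^j\rR(\mS_V)$. These are supported on the components of $\Gr_\bR$ whose orbits have even dimension. Let $\mC_0\subset\mC$ be the thick subcategory generated by $Q$.

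\begin{thm}[{\cite[Theorem 1.2.2, Proposition 3.6.1, \S\S6--8 and \S10]{Na}}]\label{Nadler}\
\begin{enumerate}
\item The orbit $\Gr_\bR^\lambda$, $\lambda\in\Lambda_S^+$, has dimension $2\langle\rho,\lambda\rangle$. It is a vector bundle over the real flag manifold $G_\bR/P_\bR^\lambda$. Its closure meets only orbits $\Gr_\bR^\mu$ with $\mu\leq\lambda$.
\item The functor $\rR$ is monoidal and preserves hypercohomology.
\item There is a tensor equivalence $\Rep(H)\is Q$, $W\mapsto\IC_W$. The group $H$ is connected and reductive, with weight lattice $\sigma(\Lambda_T)$ and Weyl group $\rW_X$. For $\lambda\in\Lambda_S^+\cap\sigma(\Lambda_T)$, the irreducible representation $W_\lambda$ goes to $\IC_\lambda=\IC(\overline{\Gr_\bR^\lambda})$, and its dominant weights are $\leq\lambda$.
\item The group $H^j(\Gr_\bR,\IC_W)$ is the sum of the weight spaces $W(\mu)$ with $\langle\rho,\mu\rangle=j$.
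\item The tensor functor $\bigoplus_j{}^pH^j\rR$ is restriction from $\cG$ to $H$. We have ${}^pH^j\rR(\mS_V)=\IC_{V_j}$, where $V_j$ is the weight $j$ space of a cocharacter $\varpi$ which centralizes $H$ and is conjugate to $2\rho_L$.
\end{enumerate}
\end{thm}

The Lie algebra $\fh$ is the product of the contributions of the centre and of the simple factors of $\fg_\bR$. The latter are listed in \cite[Table 1]{Na}.

Now suppose that $G_\bR$ is connected; then so is $K$. Put
\[A(V)=\Ext^*_\mC(\delta,\rR(\mS_V)),\qquad A=\bigoplus_{V\text{ irreducible}}A(V)\otimes V^*.\]
This is a graded algebra with an action of $\cG$, and $A(V)=(A\otimes V)^{\cG}$.\footnote{A change of Koszul sign conventions multiplies the product of elements of degrees $n$ and $n'$ by $(-1)^{nn'}$. Multiplying the elements of odd degree by $\sqrt{-1}$ undoes this, so we ignore such signs.} Its invariant subalgebra is $R_K=H^*_K(\mathrm{pt})$.

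\begin{thm}[{\cite[Theorem 1.1, \S1.2 and Theorem 13.4]{CN}, \cite[Theorem 93]{CY}}]\label{CN}
Let $G_\bR$ be connected.
\begin{enumerate}
\item There is an equivalence $\mC\is D^b(\fL X/\fL^+G)$ compatible with the Hecke actions of $\Rep(\cG)$. It sends $\delta$ to the basic sheaf $\delta_X$ supported on $\fL^+X$.
\item The Hecke action preserves semisimplicity. In particular $\rR(\mS_V)\is\bigoplus_j\IC_{V_j}[-j]$.
\item The algebra $A$ is commutative and the underlying dg-algebra is formal. Hence there is a $\Rep(\cG)$-linear equivalence $\mC_0\is D^{\cG}_\perf(A)$ sending $\rR(\mS_V)$ to $A\otimes V$.
\end{enumerate}
\end{thm}

\subsection{Connected minimal parabolics}

\begin{lemma}\label{connected}
The group $P_\bR$ is connected if and only if $\sigma(\Lambda_T)=\Lambda_S$. In that case every parabolic subgroup of $G_\bR$, including $G_\bR$ itself, is connected.
\end{lemma}
\begin{proof}
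Write $P_\bR=M_\bR A_\bR N_\bR$ with $M_\bR$ compact. The group $T_\bR\cap M_\bR$ is the centralizer of a maximal torus in $M_\bR$. It meets every component of $M_\bR$ \cite[Theorem 7.53]{Kn}, and it is connected if $M_\bR$ is. So $P_\bR$ is connected if and only if $T_\bR$ is.

The torus $T_\bR$ is a product of copies of $\bR^\times$, $\mathrm U(1)$ and $\bC^\times$. Checking each factor gives $\pi_0(T_\bR)\is\Lambda_S/\sigma(\Lambda_T)$. The last claim holds because real flag manifolds are connected.
\end{proof}

Let $e$ be a principal nilpotent element of $\check L$, and define
\begin{equation}\label{sX}
s_X=2\dim H+2\rk K-\rk G-\dim\cg_e.
\end{equation}
For a factor of type $C$, write the restricted roots as $\pm x_i\pm x_j$, of multiplicity $m$, and $\pm2x_i$, of multiplicity $m'$. Let $\epsilon_1,\dots,\epsilon_r$ be the basis dual to $x_1,\dots,x_r$.

\begin{table}[ht]
\small
\[\begin{array}{l|c|c|c|c|c|c}
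\fg_\bR&(r,m,m')&\fh&e&2\rk K-\rk G&\dim\cg_e&s_X\\ \hline
\text{compact, rank }n&&0&\text{regular}&n&n&0\\
\text{complex }\mathfrak s&&\check{\mathfrak s}&0&0&2\dim_\bC\mathfrak s&0\\
\mathfrak{sl}_n(\bH)&&\mathfrak{sl}_n&(2^n)&1&2n^2-1&0\\
\mathfrak{so}(2n-1,1)&&\mathfrak{sl}_2&(2n-3,1^3)&n-2&n+4&0\\
\mathfrak e_{6(-26)}&&\mathfrak{sl}_3&D_4&2&18&0\\
\mathfrak{su}(p,p+k)&&\mathfrak{sp}_{2p}&(k,1^{2p})&2p+k-1&4p^2+4p+k-1&0\\
\mathfrak{sp}(p,p+k)&&\mathfrak{sp}_{2p}&(2k+1,2^{2p})&2p+k&4p^2+4p+k&0\\
\mathfrak{so}^*(4p+2)&&\mathfrak{sp}_{2p}&(2^{2p},1^2)&2p+1&4p^2+4p+1&0\\
\mathfrak e_{6(-14)}&&\mathfrak{sp}_4&A_3&6&26&0\\
\mathfrak f_{4(-20)}&&\mathfrak{sp}_2&C_3&4&10&0\\ \hline
\mathfrak{su}(p,p)&(p,2,1)&\mathfrak{sp}_{2p}&0&2p-1&4p^2-1&4p\\
\mathfrak{sp}(p,p)&(p,4,3)&\mathfrak{sp}_{2p}&(2^{2p},1)&2p&4p^2+2p&2p\\
\mathfrak{so}^*(4p)&(p,4,1)&\mathfrak{sp}_{2p}&(2^{2p})&2p&4p^2&4p\\
\mathfrak{so}(2n,1)&(1,-,2n-1)&\mathfrak{sp}_2&(2n-2,1^2)&n&n+4&2\\
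\mathfrak{so}(2n,2)&(2,2n-2,1)&\mathfrak{sp}_4&(2n-3,1^5)&n+1&n+13&8\\
\mathfrak e_{7(-25)}&(3,8,1)&\mathfrak{sp}_6&D_4&7&37&12
\end{array}\]
\caption{Here $k\geq1$, and $n\geq2$ in the orthogonal rows. The algebras of type $C$ are those below the line.}\label{list}
\end{table}

\begin{lemma}\label{count}
If $P_\bR$ is connected, every simple factor of $\fg_\bR$ appears in Table \ref{list}, and $s_X=\dim S_X$.
\end{lemma}
\begin{proof}
The involution $\eta$ permutes the roots lying over a given restricted root. It fixes at most one of them. So a restricted root has odd multiplicity exactly when it comes from a real root, that is, a root fixed by $\eta$.

Let $\alpha$ and $\beta$ be real roots. By Lemma \ref{connected}, $\alpha^\vee=\sigma(\lambda)$ for some $\lambda$. Hence $\langle\beta,\alpha^\vee\rangle=2\langle\beta,\lambda\rangle$ is even, and so is $\langle\alpha,\beta^\vee\rangle$. Thus $\alpha$ and $\beta$ are proportional or orthogonal. In the table of restricted root multiplicities \cite[Chapter X, Table VI]{He}, the algebras whose roots of odd multiplicity have this property are those of Table \ref{list}.

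Both $s_X$ and $\dim S_X$ are additive over the factors of $\fg_\bR$, and both vanish for a torus. So it remains to compare them row by row. The column $\fh$ is taken from \cite[Table 1]{Na}, and the dimensions of centralizers from \cite[\S6.1 and \S8.4]{CM}. The last column is $4r$ in type $C$ with $m'=1$, it is $2r$ in type $C$ with $m'>1$, and it is $0$ otherwise.
\end{proof}

\begin{remark}\label{existence}
Every row of Table \ref{list} occurs. The minimal parabolic is connected for compact and complex groups, for $\GL_n(\bH)$, $\mathrm U(p,q)$, $\Sp(p,q)$ and $\SO^*(2n)$, for $\mathrm{Spin}(n,1)$ with $n\geq3$, and for the simply connected groups of types $\mathfrak e_{6(-26)}$, $\mathfrak e_{6(-14)}$ and $\mathfrak f_{4(-20)}$.

For $\mathfrak{so}(2n,2)$ and $\mathfrak e_{7(-25)}$ one adds a central circle, as in passing from $\mathrm{SU}(p,p)$ to $\mathrm U(p,p)$. Choose a Weyl conjugate $\lambda$ of a minuscule coweight with $\sigma(\lambda)=\epsilon_1$. Let $\Lambda_T$ be spanned by the coroots and $(\lambda,1)$, with $\eta=-1$ on the new coordinate. Then $\Lambda_S=\bigoplus\bZ\epsilon_i=\sigma(\Lambda_T)$.
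\end{remark}

\section{Spectral side}\label{spectral}

\subsection{Setting}\label{setting}
In this section $H\subset\cG$ is any connected reductive subgroup. We fix a cocharacter $\varpi$ which centralizes $H$ and whose derivative $h$ is the neutral element of some $\mathfrak{sl}_2$-triple. It defines a grading $\cg=\bigoplus\cg_j$. We identify $\cg^*$ with $\cg$ by an invariant form.

Let $A=\bigoplus_{n\in\bZ}A^n$ be a commutative graded algebra with a rational action of $\cG$, and put $\cM=\Spec A$. We do not assume that $A$ is finitely generated. The group $\Gm$ acts on $\cM$ so that $a(z\cdot x)=z^na(x)$ for $a\in A^n$. We make three assumptions.
\begin{enumerate}
\item[(A1)] $A$ has an invariant Poisson bracket of degree $-2$. There is an equivariant linear map $\cg\to A^2$, $\xi\mapsto\mu_\xi$, with $\{\mu_\xi,a\}=\xi\cdot a$. We write $\mu:\cM\to\cg$ for this moment map.
\item[(A2)] $\cM=\cG\times^HZ$, where $Z=\Spec B$ and $B=\bigoplus_{n\geq0}B^n$ is a graded domain with $B^0=\bC$. The action of $\Gm$ is $z\cdot[g,y]=[g\varpi(z),z\cdot y]$.
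\item[(A3)] There is a nonzero $\Delta\in A^{\cG}$ such that $\cM^\circ=\{\Delta\neq0\}$ is a smooth variety on which the bracket is nondegenerate.
\end{enumerate}

Let $o\in Z$ be the vertex, $\fm_o\subset A$ its ideal, and $e=\mu(o)$. Put $Z^\circ=Z\cap\cM^\circ$. It is a nonempty smooth irreducible variety, and $\cM^\circ=\cG\times^HZ^\circ$. Define
\begin{equation}\label{s}
s=\dim Z^\circ-\dim(\cg_e/\fh).
\end{equation}

\subsection{The base point}
The twisted action $z\diamond x=\varpi(z)^{-1}z\cdot x$ commutes with $H$, fixes $o$, and restricts to the given action on $Z$. Let $A=\bigoplus A_k$ be the corresponding grading, and call $k$ the \emph{weight}. We have
\[\{A_k,A_l\}\subset A_{k+l-2},\qquad\mu_\xi\in A_{j+2}\quad\text{for }\xi\in\cg_j.\]
In particular $e\in\cg_2$.

The bracket induces a skew form $\pi(a,b)=\{a,b\}(o)$ on the cotangent space $\fm_o/\fm_o^2$. It pairs weight $k$ with weight $2-k$. Let $N\subset\fm_o/\fm_o^2$ be the conormal space to the orbit $\cG\cdot o$. Restriction to $Z$ identifies $N$ with $B^{>0}/(B^{>0})^2$. So the weights of $N$ are positive, and $N_1=B^1$.

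\begin{lemma}\label{base point}\
\begin{enumerate}
\item We have $\rad\pi\subset N$. If $\xi\in\cg_e$ then $d_o\mu_\xi\in N$. If $d_o\mu_\xi\in\rad\pi$ then $\xi\in\fh$.
\item The elements $e$ and $h$ belong to an $\mathfrak{sl}_2$-triple $(e,h,f)$ centralized by $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first and third claims follow from $\pi(\mu_\xi,a)=(\xi\cdot a)(o)$, since the stabilizer of $o$ is $H$. For the second, the derivative of $\mu_\xi$ at $o$ along $\xi'\in\cg$ is $\pm\langle\xi',[e,\xi]\rangle$.

(2) Let $\xi\in\cg_{-2}$ commute with $e$. Then $d_o\mu_\xi$ has weight $0$ and lies in $N$, so it vanishes. By (1), $\xi\in\fh\subset\cg_0$, so $\xi=0$. Thus $\on{ad}e:\cg_{-2}\to\cg_0$ is injective, and dually $[\cg_0,e]=\cg_2$. So $e$ lies in the open orbit of $Z_{\cG}(\varpi)$ on $\cg_2$.

This orbit also contains the nilpositive element of any triple with neutral element $h$. Hence $(e,h)$ extends to a triple. The element $f$ is unique, so it is fixed by $H$.
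\end{proof}

Let $\fq$ be a graded $H$-stable complement to $\fh$ in $\cg_e$, with $\fq\cap\cg_j$ placed in degree $j+2$. By the lemma, $\xi\mapsto d_o\mu_\xi$ embeds $\fq$ in $N$. The image has weights $\geq2$ and meets $\rad\pi$ trivially.

\subsection{The attracting scheme}
Let $U\subset\cG$ be the unipotent subgroup with Lie algebra $\cg_{<0}$. Its orbit $UH/H\is U$ is closed in the affine variety $\cG/H$. The preimage of this orbit is a closed subscheme $\cM^+=U\times Z$ of $\cM$. Let $J\subset A$ be its ideal.

\begin{lemma}\label{attracting}
The ideal $J$ is generated by $A_0\cap\fm_o$ and the $A_k$ with $k<0$. Moreover $\{A_k,J\}\subset J$ for all $k\leq1$.
\end{lemma}
\begin{proof}
The algebra $A/J=\mO(U)\otimes B$ has nonnegative weights, and its weight zero part is $\bC$. So the listed elements lie in $J$.

To see that they generate $J$, it suffices to treat the case $\cM=\cG/H$. In that case the quotient by the listed elements is a connected graded algebra with cotangent space $(\cg_{<0})^*$. It surjects onto the polynomial ring $\mO(U)$, which has the same cotangent space. By graded Nakayama the surjection is an isomorphism.

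For the last claim, if $k\leq1$ and $l\leq0$ then $\{A_k,A_l\}\subset A_{k+l-2}\subset J$.
\end{proof}

For $b\in B^n$ with $n>0$, let $\tilde b\in A_n$ be any lift of $1\otimes b\in A/J$. The derivative of $\tilde b$ at $o$ vanishes along $\cg_{<0}$ by $U$-invariance, and along $\cg_{\geq0}$ for reasons of weight. So $d_o\tilde b$ is the element of $N$ that corresponds to $b$.

\subsection{Splitting off polynomial factors}

\begin{prop}\label{splitting}
Let $E\subset N$ be a finite-dimensional graded $H$-submodule with $E\cap\rad\pi=0$. Then there is an $H$-equivariant isomorphism of graded algebras $B\is\Sym(E)\otimes B'$ for some graded algebra $B'$.
\end{prop}
\begin{proof}
Let $a\in A_k$ with $k\leq1$. By Lemma \ref{attracting}, $\{a,-\}$ acts on $A/J$. The composition
\[D_a:B\hookrightarrow\mO(U)\otimes B\xrightarrow{\ \{a,-\}\ }\mO(U)\otimes B\twoheadrightarrow B\]
is a derivation of degree $k-2$, and $(D_ab)(o)=\pi(a,\tilde b)$.

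The weights of $E$ are positive and $E\cap\rad\pi=0$. So $a\mapsto\pi(a,-)$ maps $\bigoplus_{k\leq1}A_k$ onto $E^*$. Choose an equivariant graded section of this map, and lift $E$ equivariantly to a graded subspace of $B^{>0}$. For a homogeneous basis $b_1,\dots,b_n$ of $E$, we obtain derivations $D_1,\dots,D_n$ with
\[\deg D_i=-\deg b_i,\qquad(D_ib_j)(o)=\delta_{ij}.\]
When the basis is ordered by degree, the matrix $(D_ib_j)$ is unitriangular.

Put $B'=B/(E)$, and write $\Sym(E)=\bC[t_1,\dots,t_n]$ with $\deg t_i=\deg b_i$. The derivation $\sum t_iD_i$ of $B[t]$ is $H$-equivariant. It is locally nilpotent, because each $D_i$ lowers degrees in $B$. Consider the equivariant graded homomorphism
\[\tau:B\xrightarrow{\ \exp(\sum t_iD_i)\ }B[t]\longrightarrow B'[t].\]
Modulo $(t)$ it is the quotient map, and $\tau(b_j)\equiv\sum_it_iD_ib_j$ modulo $(t)^2$. So $\tau$ sends $(E)$ into $(t)$, and the composition
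\[B'\otimes\Sym(E)\twoheadrightarrow\on{gr}_{(E)}B\xrightarrow{\ \on{gr}\tau\ }B'[t]\]
is an invertible linear change of variables. Hence $\on{gr}\tau$ is an isomorphism. Both filtrations are finite in each degree, so $\tau$ is an isomorphism.
\end{proof}

\subsection{Functions of degree one}
Call a representation of $H$ \emph{small} if it has the form $\bigoplus_i\std_i^{\oplus k_i}$ with $k_i\leq2$, where the $\std_i$ are symplectic vector spaces on which $H$ acts through a surjection $H\to\prod_i\Sp(\std_i)$.

\begin{prop}\label{nondegenerate}
If $F\subset B^1$ is a small submodule of dimension $s$, then $\pi$ is nondegenerate on $F$.
\end{prop}
\begin{proof}
Write $F=F_0\oplus F_1$, where $F_0$ is the radical of $\pi|_F$. Let $Y=U\times Z^\circ$. It is a smooth irreducible subvariety of $\cM^\circ$ of codimension $c=\dim(\cg/\fh)-\dim\cg_{<0}$.

Fix $y\in Y$ and let $\mN\subset T_y^*\cM^\circ$ be the conormal space of $Y$. By Lemma \ref{attracting}, $\mN$ is isotropic, and $d_ya\in\mN^\perp$ for every $a\in A_1$. Using \eqref{s} and $\dim\cg_e=\dim\cg_0+\dim\cg_1$, we find that the symplectic space $\mN^\perp/\mN$ has dimension
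\[\dim\cM^\circ-2c=s+\dim\cg_1.\]
For $a,a'\in A_1$, the function $\{a,a'\}$ lies in $A_0$, so it is constant on $\cM^+$. Hence the map
\[A_1\to\mN^\perp/\mN,\qquad a\mapsto d_ya,\]
carries $\pi$ to the symplectic form.

Apply this map to the functions $\mu_\xi$, $\xi\in\cg_{-1}$, and $\tilde b$, $b\in F$. On $\cg_{-1}$ the form is $\langle e,[\xi,\xi']\rangle$, which is nondegenerate. The space $\cg_{-1}$ is orthogonal to $F$, because $1\otimes b$ is $U$-invariant. So the images of $\cg_{-1}$ and $F_1$ span a nondegenerate subspace, whose orthogonal complement has dimension $s-\dim F_1=\dim F_0$. The image of $F_0$ is an isotropic subspace of this complement.

Since $\mN^\perp/\mN\subset T_y^*Y$, the map $\phi:Y\to F_0^*$ defined by the functions in $F_0$ has rank at most $\frac12\dim F_0$ at every point. Therefore $I=\overline{\phi(Y)}$ satisfies
\begin{equation}\label{half}
\dim I\leq\tfrac12\dim F_0.
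\end{equation}

The variety $I=\overline{\phi(Z^\circ)}$ is irreducible and $H$-stable. It lies in no proper linear subspace, because $B$ is a domain. Write $F_0^*=\bigoplus_i\std_i^{\oplus l_i}$ with $l_i\in\{1,2\}$, the sum running over the indices that occur, and put $2r_i=\dim\std_i$. Choose $v\in I$ with all components nonzero.

The orbit $H\cdot v$ is a product of orbits of the groups $\Sp(\std_i)$. The $i$-th factor has dimension $2r_i$ if $l_i=1$, or if $l_i=2$ and the two components are proportional. Otherwise it has dimension $4r_i-1$. This dimension is always at least $l_ir_i$, with equality only for two proportional components.

By \eqref{half}, equality holds for every $i$, and $I=\overline{H\cdot v}$. If $F_0\neq0$, then $I$ lies in the proper subspace defined by the proportionality relations. This is a contradiction, so $F_0=0$.
\end{proof}

\begin{thm}\label{structure}
Assume \textup{(A1)--(A3)}.
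\begin{enumerate}
\item We have $B\is\Sym(\fq)\otimes B'$, where $B'$ is a connected graded domain of transcendence degree $s$.
\item Suppose that $B^1$ contains a small submodule $F$ of dimension $s$. Then $B\is\Sym(F\oplus\fq)$ and $N=F\oplus\fq$, and $\cM$ is a smooth symplectic variety.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is Proposition \ref{splitting} for $E=\fq$. The algebra $B'$ is a domain because it embeds in $B$.

For (2), take $E=F\oplus\fq$. The radical of $\pi$ is graded, and $F$ and $\fq$ lie in different weights. So $E\cap\rad\pi=0$ by Proposition \ref{nondegenerate}. Hence $B\is\Sym(E)\otimes B'$, where $B'$ is a connected graded domain of transcendence degree $0$. In such a domain a nonzero element of positive degree would be transcendental, so $B'=\bC$.

It follows that $\cM$ is smooth and $N=E$. By Lemma \ref{base point}(1), $\rad\pi=0$. The degeneracy locus of the bracket is closed and stable under $\cG\times\Gm$. It would contain $o$ if it were nonempty, so it is empty.
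\end{proof}

\section{Constructible side}\label{constructible}

In this section $G_\bR$ is connected and $A$ is the Ext algebra of Section \ref{groups}. We verify (A1)--(A3), and then construct the functions of degree one.

\subsection{The Ext algebra on $\Gr_K$}
Let $i:\Gr_K\to\Gr$ be the inclusion, and let $\Gm$ act by loop rotation, with $H^*_{\Gm}(\mathrm{pt})=\bC[\hbar]$. For an $\fL^+G\rtimes\Gm$-equivariant complex $\mF$ on $\Gr$, put
\[\Gamma(\mF)=H^*_{\fL^+K}(\Gr_K,i^!\mF),\qquad\Gamma_\hbar(\mF)=H^*_{\fL^+K\rtimes\Gm}(\Gr_K,i^!\mF).\]
The twisted external product of two classes supported on $\Gr_K$ is a class of $\mF\tilde\boxtimes\mF'$ supported on $\Gr_K\tilde\times\Gr_K$. The convolution map sends this locus to $\Gr_K$. We obtain products
\begin{equation}\label{product}
\Gamma_\hbar(\mF)\otimes_{\bC[\hbar]}\Gamma_\hbar(\mF')\to\Gamma_\hbar(\mF\star\mF'),
\end{equation}
and similarly for $\Gamma$. They are associative, unital, and natural in $\mF$ and $\mF'$.

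\begin{lemma}\label{on GrK}
There are natural isomorphisms $A(V)\is\Gamma(\mS_V)$, compatible with products.
\end{lemma}
\begin{proof}
By Theorem \ref{CN}(1) we may compute on $\fL X/\fL^+G$. The sheaf $\delta_X$ is supported on the closed substack $\fL^+X/\fL^+G=B\fL^+K$. The Hecke modifications that start in this substack form an ind-proper map
\[m:\fL^+K\backslash\Gr\to\fL X/\fL^+G,\]
and $\delta_X\star\mF=m_*\mF$. The preimage of $B\fL^+K$ under $m$ is $\fL^+K\backslash\Gr_K$. Base change gives $\Ext^*(\delta_X,m_*\mF)=\Gamma(\mF)$.

Chains of two modifications starting in $B\fL^+K$ form $\fL^+K\backslash(\Gr\tilde\times\Gr)$. Those that stay in $B\fL^+K$ form $\fL^+K\backslash(\Gr_K\tilde\times\Gr_K)$. The same base change therefore identifies composition of Ext classes with the product on $\Gamma$.
\end{proof}

\begin{lemma}\label{free}
The module $\Gamma_\hbar(\mS_V)$ is free over $R_K[\hbar]$, and $\Gamma_\hbar(\mS_V)/\hbar=A(V)$. In particular $A$ is free over $R_K$.
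\end{lemma}
\begin{proof}
We may assume that $V$ is irreducible. Then all the costalks of $\mS_V$ lie in degrees of one parity. The Iwahori orbits of $K$ pave $\Gr_K$ by affine spaces. The $!$-restriction of $\mS_V$ to each of them has constant cohomology sheaves, in degrees of that same parity. So $H^*(\Gr_K,i^!\mS_V)$ lies in one parity. Since $K$ is connected, the spectral sequence for equivariant cohomology degenerates.
\end{proof}

\subsection{Localization}
Let $T_K\subset K$ be a maximal torus. Its centralizer in $G$ is a maximal torus of $G$, whose dual we identify with $\check T$. Let $\check T_0$ be the kernel of $\check T\to\check T_K$. It is a torus of dimension $\rk G-\rk K$.

Let $\Delta\in R_K$ be the product of the restrictions to $\ft_K$ of all the roots of $G$. It is nonzero. The Weyl group of $K$ acts freely on $\ft^\circ=\{\Delta\neq0\}\subset\ft_K$.

\begin{prop}\label{localization}
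There is a $\cG$-equivariant isomorphism of $\mO(\ft^\circ)$-algebras
\[A\otimes_{R_K}\mO(\ft^\circ)\is\mO(\cG/\check T_0)\otimes\mO(\ft^\circ).\]
Hence $\cM^\circ=\{\Delta\neq0\}$ is a smooth irreducible variety of dimension $\dim G+2\rk K-\rk G$, and all its stabilizers are conjugate to $\check T_0$.
\end{prop}
\begin{proof}
Forgetting supports gives a map
\[\Gamma(\mS_V)\to H^*_K(\Gr,\mS_V)=R_K\otimes_{H^*_G(\mathrm{pt})}H^*_G(\Gr,\mS_V).\]
The product on the target is also given by twisted external products, and $R_K$ is central in $A$. So the map respects products.

Extend scalars to $\mO(\ft^\circ)$. By the localization theorem, the target becomes the direct sum of the contributions of the fixed points $t^\mu$, where $\mu$ runs over all the coweights of $Z_G(T_K)$. This decomposition is compatible with tensor products and splits the Mirkovi\'c--Vilonen filtration. So it identifies the target, as a tensor functor of $V$, with $V\otimes\mO(\ft^\circ)$ graded by the weight spaces $V(\mu)$; see \cite[\S3]{G1} and \cite[\S2]{YZ}.

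The source becomes the sum of the contributions of the fixed points lying in $\Gr_K$. These are the coweights of $T_K$, so the source is $V^{\check T_0}\otimes\mO(\ft^\circ)$. Summing over $V$ gives the isomorphism. The remaining claims follow by descent along the finite \'etale map $\ft^\circ\to\Spec R_K[\Delta^{-1}]$.
\end{proof}

\subsection{The Poisson bracket}
The products \eqref{product} make $A_\hbar=\bigoplus_V\Gamma_\hbar(\mS_V)\otimes V^*$ into a graded associative $\bC[\hbar]$-algebra with an action of $\cG$. By Lemma \ref{free}, it is a flat deformation of the commutative algebra $A$. So $\hbar^{-1}[-,-]$ induces an invariant Poisson bracket of degree $-2$ on $A$.

\begin{prop}\label{Poisson}
Conditions \textup{(A1)} and \textup{(A3)} hold, and the $\cG$-orbits in $\cM^\circ$ are coisotropic. The homomorphism $\mu^*:\Sym(\cg[-2])\to A$ is the one induced on Ext algebras by the functor $\mF\mapsto\delta_X\star\mF$.
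\end{prop}
\begin{proof}
Let $U_\hbar$ be the Rees algebra of $U(\cg)$. By \cite[Theorems 2 and 5]{BF}, the functor $V\mapsto\mS_V$ extends to a monoidal functor from the graded free Harish-Chandra bimodules $U_\hbar\otimes V$ to $\fL^+G\rtimes\Gm$-equivariant complexes on $\Gr$.\footnote{A central isogeny reduces the case of reductive $G$ to those of a semisimple group and of a torus. The latter is immediate.} Modulo $\hbar$, this functor gives the identification of $\Sym(\cg[-2])$ with the Ext algebra of $\Gr$.

Let $\xi_k$ and $\xi^k$ be dual bases of $\cg$ and $\cg^*$. The element $\sum\xi_k\otimes\xi^k\in U_\hbar\otimes\cg^*$ defines a morphism $u:\mS_\bC\to\mS_{\cg^*}[2]$. The class
\[\tilde\mu=\Gamma_\hbar(u)(1)\in(A_\hbar^2\otimes\cg^*)^{\cG}\]
is an equivariant linear map $\xi\mapsto\tilde\mu_\xi$ from $\cg$ to $A_\hbar^2$.

On $U_\hbar\otimes V$, the left and right actions of $\xi\in\cg$ differ by $\hbar$ times the action of $\cg$. Identify $\cg^*\otimes V$ with $V\otimes\cg^*$. Then the two morphisms
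\[u\star\mathrm{id},\ \mathrm{id}\star u:\mS_V\to\mS_{\cg^*\otimes V}[2]\]
differ by $\hbar$ times the coaction $V\to\cg^*\otimes V$. By the naturality of \eqref{product}, they send $a\in\Gamma_\hbar(\mS_V)$ to $\tilde\mu\cdot a$ and $a\cdot\tilde\mu$ respectively. So $[\tilde\mu_\xi,a]=\pm\hbar\,\xi\cdot a$ for all $a\in A_\hbar$, with a fixed sign which we absorb into the bracket. Reducing modulo $\hbar$ gives (A1) and the description of $\mu^*$.

Now let $x\in\cM^\circ$. The image of the Poisson tensor at $x$ is a symplectic vector space. By (A1) it contains the tangent space to the orbit of $x$, which has dimension $w=\dim G-\rk G+\rk K$. On this tangent space the form is $\pm\langle\mu(x),[\xi,\xi']\rangle$, so its rank $w'$ is at most $\dim G-\rk G$.

A symplectic space which contains a subspace of dimension $w$ and rank $w'$ has dimension at least $2w-w'$. Equality holds only if the subspace is coisotropic. Here
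\[2w-w'\geq\dim G+2\rk K-\rk G=\dim\cM^\circ.\]
So the bracket is nondegenerate at $x$, and the orbit is coisotropic.
\end{proof}

\subsection{The closed orbit}

\begin{prop}\label{slice}
Condition \textup{(A2)} holds for $H=\cG_X$ and the cocharacter $\varpi$ of Theorem \ref{Nadler}. There are isomorphisms
\begin{equation}\label{Ext}
\Ext^n_\mC(\IC_W,\IC_{W'})\is(B^n\otimes\Hom(W,W'))^H,
\end{equation}
and an equivalence $\mC_0\is D^H_\perf(B)$ which sends $\IC_W$ to $B\otimes W$.
\end{prop}
\begin{proof}
\emph{The base point.} Regard the elements of $A(V)$ as equivariant maps $\cM\to V$. An element $a$ of degree $n$ is also a morphism $\delta\to\rR(\mS_V)[n]$. Applying ${}^pH^0$ gives a morphism $\delta\to\IC_{V_n}$, that is, a vector in $V_n^H$. This assignment is natural in $V$, and it is multiplicative by Theorem \ref{Nadler}(5). So it is evaluation at a point $o\in\cM$. This point is fixed by $H$ and satisfies $z\cdot o=\varpi(z)o$.

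By Theorem \ref{CN}(2), the evaluation map $A(V)\to V^H$ is surjective. So $A\to\mO(\cG/H)$ is surjective. In other words, the orbit of $o$ is closed and isomorphic to $\cG/H$.

\emph{The slice.} Choose a finite-dimensional $\cG\times\Gm$-submodule of $\mO(\cG/H)$ which generates it as an algebra. Lift it equivariantly to $A$, and let $A'\subset A$ be the subalgebra generated by the lift. The $\cG\times\Gm$-invariants of $A'$ lie in $\Ext^0(\delta,\delta)=\bC$.

A consequence of Luna's slice theorem says that an affine variety with a reductive group action and only constant invariants has an equivariant retraction onto its closed orbit (\cite{Lu}, \cite[Theorem 6.7]{PV}). Applying this to $\Spec A'$, we obtain an equivariant retraction $\cM\to\cG/H$. Let $Z=\Spec B$ be its fibre through $o$, graded by the twisted action. Then $\cM=\cG\times^HZ$, with the action of $\Gm$ required in (A2).

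\emph{Morphisms.} Restriction to $Z$ is fully faithful on equivariant modules. It sends $A\otimes V$ to $\bigoplus_jB\otimes V_j[-j]$. Hence the graded category of the objects $\rR(\mS_V)$, with Ext groups as morphisms, is equivalent to the graded category of these free $B$-modules. Extend this equivalence to shifts, finite sums and direct summands.

By the definition of $o$, taking perverse cohomology corresponds to taking the fibre at $o$. Every irreducible $W$ occurs in some $V_j$, so $B\otimes W$ corresponds to a semisimple complex. This complex has perverse cohomology $\IC_W$ in degree $0$ and no other, so it is $\IC_W$. This proves \eqref{Ext}. Since the $\IC_W$ are perverse, \eqref{Ext} shows that $B^n=0$ for $n<0$ and $B^0=\bC$.

By Theorem \ref{CN}(3), $\mC_0$ is the category of perfect modules over the graded category above, with zero differential. This category of modules does not change when shifts, sums and summands are added. So it is $D^H_\perf(B)$.

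\emph{Integrality.} Each $(B\otimes W)^H$ is a summand of some $A(V)$, so $B$ is torsion-free over $R_K$ by Lemma \ref{free}. Thus $B\subset\mO(Z^\circ)$. The variety $Z^\circ$ is smooth and irreducible, because $\cM^\circ=\cG\times^HZ^\circ$ is and $H$ is connected. So $B$ is a domain.
\end{proof}

By Lemma \ref{base point}(2), $e=\mu(o)$ is conjugate to a principal nilpotent element of $\check L$, and it lies in a triple as in Section \ref{intro real}. By Proposition \ref{localization}, the integer $s$ of \eqref{s} equals the integer $s_X$ of \eqref{sX}.

\subsection{First Ext groups}

\begin{prop}\label{Ext1}
Suppose $P_\bR$ is connected. For a factor of $\fg_\bR$ of type $C$, put $\nu=\epsilon_1$. Then $W_\nu$ is the standard representation of the corresponding factor $\mathfrak{sp}_{2r}$ of $\fh$, and
\[\dim\Ext^1_\mC(\delta,\IC_\nu)=\begin{cases}2&\text{if }m'=1,\\1&\text{if }m'>1.\end{cases}\]
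\end{prop}
\begin{proof}
The coweight $\nu$ is the coroot of the real root lying over $2x_1$, so it belongs to $\Lambda_S^+$. The multiplicity $m$ is even by Table \ref{list}. Hence the numbers
\[\langle\rho,\epsilon_i\rangle=m'+(r-i)m\]
are odd. Put $\ell=\langle\rho,\nu\rangle$, so that $\dim\Gr_\bR^\nu=2\ell$.

\emph{The orbit closure.} Let $\mu<\nu$ be a dominant real coweight. Then $\mu$ lies in the coroot lattice of the factor and is shorter than $\nu$. Its coordinates are either all in $\bZ$ or all in $\bZ+\frac12$. So $\mu=0$ or $\mu=(\frac12,\dots,\frac12)$. The latter is a nonzero minuscule coweight, so it is not in the coroot lattice. Hence $\overline{\Gr_\bR^\nu}$ is the union of $\Gr_\bR^\nu$ and the base point, whose inclusion we denote by $i_0$.

\emph{The weights.} The weights of $W_\nu$ are the $\pm\epsilon_i$, each with multiplicity one, and possibly $0$. A shift of $\IC_\nu$ is a summand of $\rR(\mS_V)$ for some irreducible $V$. So $IH^*=H^*(\Gr_\bR,\IC_\nu)$ lies in one parity. By Theorem \ref{Nadler}(4), the weight $0$ does not occur.

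Thus $W_\nu$ has dimension $2r$, and it is the standard representation. The group $IH^j$ is one-dimensional for $j=\pm\langle\rho,\epsilon_i\rangle$ and zero otherwise.

\emph{The open orbit.} The orbit $\Gr_\bR^\nu$ retracts onto the compact manifold $\mP=G_\bR/P_\bR^\nu$. The Bruhat cells of $\mP$ are indexed by the $\pm\epsilon_i$. The dimension of a cell is the sum of the multiplicities of the positive restricted roots that are negative on its index. So there are $r$ cells of even dimension and $r$ cells of odd dimension, namely
\[0,\ m,\ \dots,\ (r-1)m\qquad\text{and}\qquad\ell,\ \ell+m,\ \dots,\ \ell+(r-1)m.\]
Consider the exact sequence
\[H^j(i_0^!\IC_\nu)\to IH^j\to H^{j+\ell}(\mP)\to H^{j+1}(i_0^!\IC_\nu).\]
We have $H^j(i_0^!\IC_\nu)=0$ for $j\leq0$. So $IH^j\is H^{j+\ell}(\mP)$ for $j<0$, and the even cohomology of $\mP$ has dimension $r$. Since $\chi(\mP)=0$, the odd cohomology also has dimension $r$. Thus every cell contributes, and $H^\ell(\mP)=\bC$.

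Moreover $H^{\ell+1}(\mP)=0$, as there is no cell of that dimension, and $IH^0=0$. The sequence becomes
\[0\to H^\ell(\mP)\to H^1(i_0^!\IC_\nu)\to IH^1\to0.\]
The group $IH^1$ is one-dimensional if $m'=1$ and zero otherwise. Finally, $K$ is connected and the costalk vanishes below degree $1$. So
\[\Ext^1_\mC(\delta,\IC_\nu)=H^1_K(i_0^!\IC_\nu)=H^1(i_0^!\IC_\nu).\qedhere\]
\end{proof}

\section{Main results}\label{results}

\subsection{Connected real groups}

\begin{thm}\label{general}
Let $G_\bR$ be any connected real form. There is an equivalence $\mC_0\is D^{\cG_X}_\perf(B)$ sending $\IC_W$ to $B\otimes W$, where
\[B\is\Sym\Big(\bigoplus_{j\geq0}(\cg_e/\cg_X)_j[-j-2]\Big)\otimes B'\]
and $B'$ is a connected graded domain of transcendence degree $s_X$.
\end{thm}
\begin{proof}
Conditions (A1)--(A3) hold by Propositions \ref{Poisson} and \ref{slice}. Combine Proposition \ref{slice} with Theorem \ref{structure}(1).
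\end{proof}

\subsection{Derived Satake equivalence for real groups}

\begin{thm}\label{main}
For a real form $G_\bR$, the following are equivalent.
\begin{enumerate}
\item The group $P_\bR$ is connected.
\item There is an equivalence $\mC\is D^{\cG_X}_\perf(B)$ sending each $\IC_W$ to $B\otimes W$, for some dg-algebra $B$.
\item $\mC=\mC_0$.
\end{enumerate}
When they hold, one can take $B=\Sym(V_X)$.
\end{thm}
\begin{proof}
Assume (1). By Lemma \ref{connected}, the groups $G_\bR$ and $P_\bR^\lambda$ are connected, and $\sigma(\Lambda_T)=\Lambda_S$. So every equivariant local system on an orbit in $\Gr_\bR$ is trivial, and every $\IC_\lambda$ lies in $Q$. Induction on the support gives $\mC=\mC_0$. Now Theorem \ref{general} gives (2).

To compute $B$, apply Proposition \ref{Ext1} to each factor of type $C$. By \eqref{Ext} and the self-duality of $\std$, the module $B^1$ contains $S_X$. Different factors of $\fg_\bR$ give different simple factors of $\fh$, so $S_X$ is small. By Lemma \ref{count}, $\dim S_X=s_X$. Theorem \ref{structure}(2) therefore gives
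\[B\is\Sym(S_X[-1]\oplus\fq)=\Sym(V_X).\]

Condition (2) implies (3), because the modules $B\otimes W$ generate $D^{\cG_X}_\perf(B)$.

Finally, suppose that (1) fails. Then there is some $\lambda\in\Lambda_S\setminus\sigma(\Lambda_T)$. Since $2\Lambda_S\subset\sigma(\Lambda_T)$, we may take $\lambda$ dominant. Every object of $\mC_0$ is supported on the components with even-dimensional orbits, and the composition factors of its perverse cohomology lie in $Q$. If $\Gr_\bR^\lambda$ has odd dimension, the constant sheaf on its closure is not in $\mC_0$. If it has even dimension, then $\IC_\lambda\notin Q$ by Theorem \ref{Nadler}(3), so $\IC_\lambda\notin\mC_0$. In both cases (3) fails.
\end{proof}

The entries of Table \ref{answers} are obtained by decomposing $\cg$ under $\cg_X\times\mathfrak{sl}_2$. The $(j+1)$-dimensional representation of $\mathfrak{sl}_2$ contributes in degree $j+2$. For instance, for $\Sp(p,p+k)$ we have $\cg=\wedge^2(\std\otimes\bC^2\oplus\bC^{2k+1})$, which gives the first row.

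We also obtain the costalks at the base point, in the form of Kostant's generalized exponents.

\begin{corollary}
Suppose $P_\bR$ is connected. Let $\mathcal Z\subset\Spec\Sym(V_X)$ be the subscheme cut out by the $\cG_X$-invariants of positive degree. For every $\lambda\in\Lambda_S^+$ there is a graded isomorphism
\[H^*(i_0^!\IC_\lambda)\is(\mO(\mathcal Z)\otimes W_\lambda)^{\cG_X}.\]
\end{corollary}
\begin{proof}
By \eqref{Ext}, $H^*_K(i_0^!\IC_\lambda)=(B\otimes W_\lambda)^H$. By Lemma \ref{free}, this module is free over $R_K=B^H$. So ordinary cohomology is its quotient by the augmentation ideal of $R_K$.
\end{proof}

\subsection{Derived Satake equivalence for symmetric varieties}

\begin{thm}\label{relative}
Suppose $P_\bR$ is connected. Then $\cM=\Spec A$, with the bracket given by loop rotation, is a hyperspherical $\cG$-variety. It is the Whittaker induction of $S_X$ along $\cG_X\times\mathrm{SL}_2\to\cG$. There is a $\Rep(\cG)$-linear equivalence
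\[D^b(\fL X/\fL^+G)\is D^{\cG}_\perf(\mO(\cM))\]
sending $\delta_X$ to $\mO(\cM)$. On Ext groups between Satake sheaves, the functor $\mF\mapsto\delta_X\star\mF$ is pullback along $\mu$.
\end{thm}
\begin{proof}
The equivalence follows from Theorem \ref{CN} and the equality $\mC=\mC_0$. The last claim is part of Proposition \ref{Poisson}.

By Theorem \ref{structure}(2), $\cM$ is a smooth affine symplectic variety. We check the remaining conditions of \cite[\S3.5]{BZSV}.
\begin{itemize}
\item The generic orbits are coisotropic, by Proposition \ref{Poisson}.
\item The generic stabilizer is the torus $\check T_0$, so it is connected.
\item The image of $\mu$ contains the nilpotent element $e$.
\item The grading is neutral. Indeed, $\Gm$ acts on the closed orbit through $\varpi$, and $(e,h)$ extends to an $\mathfrak{sl}_2$-triple. The symplectic normal space to this orbit is dual to $N/\fq=S_X$, on which the twisted action has weight $1$.
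\end{itemize}
So $\cM$ is hyperspherical. By \cite[Theorem 3.6.1]{BZSV}, a hyperspherical variety is the Whittaker induction of the symplectic normal space to its closed $\cG\times\Gm$-orbit, along the stabilizer and the triple attached to that orbit. Here these data are $S_X$, $\cG_X$ and $(e,h,f)$.
\end{proof}

\begin{thebibliography}{CDMN}

\bibitem[BF]{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008), 39--72.

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Ring objects in the equivariant derived Satake category from Coulomb branches}, Adv. Theor. Math. Phys. 23 (2019), 253--344.

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[CDMN]{CDMN} T.-H.~Chen, S.~K.~Devalapurkar, M.~Macerato and D.~Nadler, \emph{Relative Langlands duality for linear periods}, arXiv:2610.31771.

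\bibitem[Ch1]{Ch1} T.-H.~Chen, \emph{A relative Langlands dual realization of $T^*(G/K)$ and derived Satake}, arXiv:2601.18022.

\bibitem[Ch2]{Ch2} T.-H.~Chen, \emph{Geometric Langlands on the twistor $\mathbb P^1$ and relative derived Satake}, arXiv:2612.00877.

\bibitem[CM]{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[CMNO]{CMNO} T.-H.~Chen, M.~Macerato, D.~Nadler and J.~O'Brien, \emph{Quaternionic Satake equivalence}, arXiv:2207.04078.

\bibitem[CN]{CN} T.-H.~Chen and D.~Nadler, \emph{Real groups, symmetric varieties and Langlands duality}, arXiv:2403.13995.

\bibitem[CO]{CO} T.-H.~Chen and J.~O'Brien, \emph{Lorentzian and Octonionic Satake equivalence}, arXiv:2409.03969.

\bibitem[CY]{CY} T.-H.~Chen and L.~Yi, \emph{Singularities of orbit closures in loop spaces of symmetric varieties}, arXiv:2310.20006.

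\bibitem[D]{D} S.~K.~Devalapurkar, \emph{ku-theoretic spectral decompositions for spheres and projective spaces}, preprint, 2024.

\bibitem[G1]{G1} V.~Ginzburg, \emph{Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.

\bibitem[G2]{G2} V.~Ginzburg, \emph{Pointwise purity, derived Satake equivalence, and symplectic duality}, preprint, 2025.

\bibitem[He]{He} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem[Kn]{Kn} A.~W.~Knapp, \emph{Lie groups beyond an introduction}, second edition, Birkh\"auser, 2002.

\bibitem[Lu]{Lu} D.~Luna, \emph{Slices \'etales}, Bull. Soc. Math. France, M\'emoire 33 (1973), 81--105.

\bibitem[M]{M} M.~Macerato, \emph{Levi-equivariant restriction of spherical perverse sheaves}, arXiv:2309.07279.

\bibitem[Na]{Na} D.~Nadler, \emph{Perverse sheaves on real loop Grassmannians}, Invent. Math. 159 (2005), 1--73.

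\bibitem[PV]{PV} V.~L.~Popov and E.~B.~Vinberg, \emph{Invariant theory}, in Algebraic Geometry IV, Encyclopaedia Math. Sci. 55, Springer, 1994.

\bibitem[YZ]{YZ} Z.~Yun and X.~Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory 15 (2011), 347--369.

\end{thebibliography}

\end{document}
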